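\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}
\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conjecture}[thm]{Conjecture}
\newcommand{\on}{\operatorname}
\newcommand{\sA}{\mathcal A}\newcommand{\sC}{\mathcal C}\newcommand{\sD}{\mathcal D}
\newcommand{\sE}{\mathcal E}\newcommand{\sF}{\mathcal F}\newcommand{\sG}{\mathcal G}
\newcommand{\sH}{\mathcal H}\newcommand{\sM}{\mathcal M}\newcommand{\sO}{\mathcal O}
\newcommand{\sP}{\mathcal P}\newcommand{\sT}{\mathcal T}\newcommand{\sW}{\mathcal W}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}\newcommand{\fn}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}\newcommand{\fv}{\mathfrak v}
\newcommand{\bM}{\mathbb M}\newcommand{\bL}{\mathbb L}\newcommand{\bZ}{\mathbb Z}
\newcommand{\ld}{\check}\newcommand{\Io}{\mathring I}\newcommand{\heart}{\heartsuit}
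\newcommand{\gmod}{\widehat{\fg}_{crit}\text{--}\mathsf{mod}}
\newcommand{\QCoh}{\mathsf{QCoh}}\newcommand{\Coh}{\mathsf{Coh}}
\newcommand{\Vect}{\mathsf{Vect}}\newcommand{\Whit}{\mathsf{Whit}}
\newcommand{\Op}{\on{Op}}\newcommand{\Fl}{\on{Fl}}\newcommand{\St}{\on{St}}
\newcommand{\Av}{\on{Av}}\newcommand{\Hom}{\on{Hom}}\newcommand{\ind}{\on{ind}}
\newcommand{\temp}{\mathrm{temp}}\newcommand{\GH}{\Gamma^{\on{Hecke}}}

\begin{document}

\title[Localization with ramified central characters]{Affine Beilinson-Bernstein localization at the critical level with ramified central characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Frenkel-Gaitsgory localization conjecture for the affine flag variety, for every semisimple group, and extend it to all opers with unipotent monodromy. We also show that the category of critical level modules with a given central character depends only on the underlying local system in three cases: unipotent monodromy, generic irregular opers, and all opers for $SL_2$.
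\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
In \cite{FG1}, Frenkel and Gaitsgory proposed that local geometric Langlands can be seen inside the representation theory of affine Kac-Moody algebras. At the critical level a central character is an oper on the punctured disc. The modules with that central character should form the categorical representation of the loop group attached to the underlying local system.

This makes two concrete predictions. Categories of modules should be described by $D$-modules, and opers with isomorphic local systems should have equivalent categories of modules. For opers without singularity, both were established by Raskin \cite{Ra1} in rank one and by Raskin-Yang \cite{RY} in general. Here we treat opers with singularities.

\subsection{Notation}
The field $k$ is algebraically closed of characteristic $0$, with $K=k((t))$ and $O=k[[t]]$. Let $G$ be semisimple and simply connected. We fix opposite Borels $TN$ and $TN^-$, and write $W$ for the Weyl group and $\Lambda,\ld\Lambda$ for the weight and coweight lattices. The dual group $\ld G$ is adjoint.

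We write $K_n\subset G(O)$ for the congruence subgroups, $I$ for the Iwahori subgroup, $\Io$ for its radical, and $\Fl=G(K)/I$. The critical level is integral, so we identify critically twisted $D$-modules on $G(K)$ with untwisted ones.

\subsection{Central characters}
By the Feigin-Frenkel theorem, the center at critical level is the algebra of functions on the indscheme $\Op$ of $\ld G$-opers on the punctured disc. An oper has coordinates $v_1,\dots,v_\ell\in K$. Their symbols are generators $p_i\in\on{Sym}(\fg)^G$, of degrees $d_i$.

The \emph{slope} of an oper is the least $r\geq0$ such that each $v_i$ has a pole of order at most $(r+1)d_i$. For $r>0$, the coefficients of $t^{-(r+1)d_i}$ define a point of $\ft^*/W$, the \emph{leading term}. Both depend only on the local system (cf. \cite{CK}). Let $\Op^{\leq n}$ be the subscheme where $v_i\in t^{-nd_i}O$.

For $\lambda\in\ft^*$, the Verma module $\bM_\lambda$ is supported on a fiber $\Op_\lambda$ of the residue map $\Op^{\leq1}\to\ft^*/W$. We call an oper \emph{unipotent} if its local system is regular singular with unipotent monodromy. These are exactly the points of the schemes $\Op_\lambda$ with $\lambda\in\Lambda$ and $\lambda+\rho$ antidominant. Regular opers form a closed subscheme of $\Op_{-2\rho}$.

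\subsection{Localization on the affine flag variety}
Fix such a $\lambda$, and put $Y=\ld\fn/\ld B$. There is a natural map $\pi:\Op_\lambda\to Y$, and $\QCoh(Y)$ acts on $D(\Fl)$ by \cite{AB}. Let $\gmod_\lambda$ be the renormalized DG category of modules on which the center acts through $\Op_\lambda$ (\S\ref{ss:km}). Convolution with $\bM_\lambda$, which is a twisted global sections functor, induces a functor
\[
\GH:D(\Fl)\underset{\QCoh(Y)}{\otimes}\QCoh(\Op_\lambda)\to\gmod_\lambda .
\]

\begin{conjecture}[Frenkel-Gaitsgory, {\cite[\S3]{FG3}}]\label{conj:flag}
For $\lambda=-2\rho$, the functor $\GH$ is an equivalence.
\end{conjecture}

\begin{mainthm}[Thm. \ref{t:main}]
The functor $\GH$ is an equivalence for every $G$ and every $\lambda\in\Lambda$ with $\lambda+\rho$ antidominant. In particular, Conjecture \ref{conj:flag} holds.
\end{mainthm}

Singular weights are allowed. It follows that $G(K)$ acts on $\gmod_\lambda$, which is not clear from the definition (cf. \cite[\S6.10]{Ra1}).

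\subsection{Dependence on the oper}
For $\chi\in\Op(k)$, let $\sM_\chi$ be the naive DG category of modules with central character $\chi$. Let $\overline{\sM}_\chi$ be its quotient by the largest $G(K)$-stable subcategory concentrated in degree $-\infty$. The two have the same bounded below part, and their heart is the usual abelian category $\gmod_\chi^\heart$.

Frenkel and Gaitsgory conjectured that this category, with its $G(K)$-action, depends only on the local system underlying $\chi$ (see the introductions to \cite{FG1,FG2}). We prove the following cases.

\begin{thm}\label{t:indep}
Let $\chi_1,\chi_2\in\Op(k)$ have isomorphic local systems. Assume one of the following:
\begin{enumerate}
\item They are unipotent.
\item Their slope is a positive integer and their leading term is regular semisimple.
\item $G=SL_2$.
\end{enumerate}
Then there is a $G(K)$-equivariant $t$-exact equivalence $\overline{\sM}_{\chi_1}\simeq\overline{\sM}_{\chi_2}$. In particular,
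\[
\gmod_{\chi_1}^\heart\simeq\gmod_{\chi_2}^\heart .
\]
\end{thm}

Case (2) covers a dense open subset of $\Op^{\leq n}$ for every $n\geq2$. It comes from a localization theorem for these irregular opers, Theorem \ref{t:wild}. Case (3) removes the regularity hypothesis from the equivalences of abelian categories in \cite[\S1.11]{Ra1}.

In higher rank we do not prove the conjecture for the remaining opers. We also do not address the conjecture of \cite{FG3} that global sections are exact for their new $t$-structure on $D(\Fl)$.

\subsection{Previously known results}
For $\lambda=-2\rho$, Frenkel and Gaitsgory \cite{FG3} showed that $\GH$ is fully faithful and is an equivalence on $\Io$-equivariant objects. Nam \cite{Na} recently gave a spectral description of the $I$-equivariant category $\gmod^I$, for all integral weights at once. Our argument overlaps with these works on Iwahori invariants, and like Nam's it uses temperedness. What is new in the Main Theorem is the treatment of modules with no Iwahori equivariance.

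For irregular opers, Chen-Kamgarpour \cite{CK} and Yang \cite{Ya} matched depth with slope, and Yi \cite{Yi} computed central supports of modules induced from toral data. We know of no earlier cases of Theorem \ref{t:indep} for irregular opers.

\subsection{Sketch of the proof}
As in \cite{Ra1}, we first compare Whittaker categories. By Bezrukavnikov's theorem, this gives an equivalence of \emph{tempered quotients}. Central sheaves act exactly on Kac-Moody modules, and we deduce that the tempered quotient loses only objects in degree $-\infty$. This gives full faithfulness.

For essential surjectivity, generation under arbitrary colimits is not enough, because of the renormalization. We build every compact object from global sections using only finite colimits and filtered colimits that are uniformly bounded below. For Iwahori equivariant objects this uses the smoothness of $\pi$. For general objects it uses a finite form of Moy-Prasad theory, modeled on \cite{Ya,RY}.

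The irregular cases adapt methods from $p$-adic groups: Heisenberg groups and intertwining as in \cite{Ho,Yu} (see \cite{KS} for a geometric version), and the comparison of close local fields \cite{Ka}.

\subsection{Structure of this paper}
In \S\S\ref{s:prelim}--\ref{s:temp} we study general categories with a $G(K)$-action. Kac-Moody modules enter in \S\ref{s:km}. In \S\ref{s:loc} we deduce the Main Theorem from two lemmas, which are proved in \S\ref{s:equiv}. The three cases of Theorem \ref{t:indep} are treated in \S\S\ref{s:exact}--\ref{s:sl2}.

\section{Preliminary material}\label{s:prelim}

\subsection{}
We use the language of \cite[\S2]{Ra1}. DG categories are cocomplete, functors are continuous, group actions are strong, and $\Hom$ is a complex. A $G(K)$-category is \emph{generated} by some objects if it is so under colimits and the action. A construction is \emph{natural} if it commutes with equivariant functors. A subcategory is \emph{thick} if it is closed under shifts, cones and summands.

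\subsection{$t$-structures}
All $t$-structures are right complete, compatible with filtered colimits, and compatible with the group action in the sense of \cite[\S10]{Ra3}. A \emph{bounded kernel} is a cohomologically bounded object of some $D(G(K)/K_n)$ with finite-dimensional support. We use the following facts; see \cite[App. B]{Ra2} and \cite[\S\S9.2, 10.3]{Ra1}.

\begin{enumerate}
\item[(T1)] If an algebraic group $H$ acts on $\sD$, the coaction $\sD\to D(H)\otimes\sD$ is conservative and $t$-exact up to shift. It is equivariant for the action on the first factor.
\item[(T2)] Convolution with a bounded kernel is left $t$-exact up to shift. It has finite amplitude on invariants for any compact open subgroup.
\item[(T3)] Let $j_{w,!},j_{w,*}$ be the standard and costandard objects on $\Fl$. On $\sC^I$, convolution with $j_{w,*}$ is right $t$-exact, and convolution with $j_{w,!}$ is left $t$-exact.
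\end{enumerate}

If a $G(K)$-stable subcategory of $\sC$ lies in $\bigcap_n\sC^{\leq-n}$, then $\sC^+$ is right orthogonal to it. The quotient therefore inherits a compatible $t$-structure with the same bounded below part.

\subsection{Whittaker categories}
Let $\psi$ be the character of $N^-(O)K_n$ that sums the coefficients of $t^{n-1}$ in the simple root coordinates of $N^-$. Put $\Whit^n(\sC)=\sC^{N^-(O)K_n,\psi}$ and $G_n=G(O)/K_n$.

\begin{enumerate}
\item[(W1)] The functor $\Psi=\Av_*^\psi[\dim N]:\sC^{\Io}\to\Whit^1(\sC)$ is $t$-exact. Up to shift, it is both left and right adjoint to $\Av_*^{\Io}$. See \cite{BBM} and \cite[Thm. 2.7.1]{Ra2}.
\item[(W2)] Let $n\geq2$, and consider $G_n$-categories $\sD$ whose Fourier support along $K_{n-1}/K_n$ lies in the regular locus of $\fg^*$. An equivariant functor between two of them is an equivalence if it is so on $\Whit^n$. Moreover, there is a natural conservative $t$-exact functor $\sD\to D(G_n)\otimes\Whit^n(\sD)$. See \cite[Thms. 3.4.1, 4.2.1, Cor. 4.7.3 and \S10.4]{Ra1}.
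\end{enumerate}

\subsection{Root exchange}\label{ss:exchange}
Let $H_1,H_2$ be subgroups of a prounipotent group, with characters $\xi$ that agree on $H_1\cap H_2$. Suppose that $H_1H_2$ is a group and that its quotient by $\ker(\xi|_{H_1\cap H_2})$ is a Heisenberg group, in which $H_1$ and $H_2$ define complementary Lagrangians of dimension $d$. Then the two functors $\Av_*[d]$ are inverse equivalences
\[
\sC^{H_1,\xi}\simeq\sC^{H_2,\xi}
\]
by \cite[Lemma 4.5.1]{Ra1}. Both are right $t$-exact, so both are $t$-exact.

\section{Descent}\label{s:descent}

\subsection{Review of Moy-Prasad theory}
For $x\in\ld\Lambda\otimes\mathbb R$, the \emph{$x$-degree} of $\fg_\alpha t^j$ is $\alpha(x)+j$. Let $K_{x,r}$ and $K_{x,r+}$ be the subgroups of degree $\geq r$ and $>r$. Put $P_x=K_{x,0}$ and $L_x=P_x/K_{x,0+}$.

For $r>0$, let $\fv_{x,r}=(K_{x,r}/K_{x,r+})^*$, viewed inside $\fg^*$ by setting $t=1$. By Fourier transform, $\sC^{K_{x,r+}}$ is a category over $\fv_{x,r}$, with fiber $\sC^{K_{x,r},\xi}$ at $\xi$. For a closed $L_x$-stable subset $\Omega\subset\fv_{x,r}$, let $\sC[\Omega]$ be the subcategory of objects supported on $\Omega$.

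One says that $\sC$ has \emph{depth} $\leq r_0$ if it is generated by the categories $\sC^{K_{x,r_0+}}$.

\begin{thm}[{\cite{Ya}, \cite[\S2]{RY}}]\label{t:mp}
\begin{enumerate}
\item $\sC$ has depth $\leq r_0$ if and only if $\sC^{K_{x,r+}}$ is supported on the unstable locus of $\fv_{x,r}$ for all $x$ and all $r>r_0$.
\item The unstable locus is a finite union of $L_x$-orbits. Each orbit contains a point that is trivial on some $K_{y,r}$ with $K_{x,r+}\subset K_{y,r}\subset K_{x,r}$.
\item $\sC$ has depth $0$ if and only if it is generated by $\sC^{\Io}$.
\end{enumerate}
\end{thm}

\subsection{A criterion for equivalences}
The following is a variant of the argument of \cite{BGO}.

\begin{lem}\label{l:morita}
Let $\sC\mapsto\sC^\dagger$ be one of the operations $\sC^I$, $\sC^{\Io}$, $\sC[\Omega]$. Let $F:\sC\to\sD$ be equivariant, with $\sC$ and $\sD$ generated by $\sC^\dagger$ and $\sD^\dagger$. If $F^\dagger$ is an equivalence, then so is $F$.
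\end{lem}

\begin{proof}
Consider the convolution functor to $\sC$ from, respectively,
\[
D(\Fl)\otimes\sC^I,\qquad D(G(K))\otimes_{D(I)}\sC^{\Io},\qquad D(G(K))\otimes_{D(P_x)}\sC[\Omega].
\]
It has a natural continuous right adjoint, because partial affine flag varieties are ind-proper and $\Omega$ is closed. The right adjoint is conservative by the generation hypothesis, so it is monadic. The same holds for $\sD$, and $F$ identifies the two monads.
\end{proof}

\subsection{Categories supported on finitely many orbits}

\begin{lem}\label{l:orbit}
Let $r>0$, and suppose $\sC^{K_{x,r+}}$ is supported on finitely many orbits $L_x\xi_j$.
\begin{enumerate}
\item Each $M\in\sC^{K_{x,r+}}$ lies in the thick subcategory spanned by objects $\sE\star\sE'\star M$, where $\sE,\sE'$ are bounded kernels and $\sE'\star M\in\sC^{K_{x,r},\xi_j}$ for some $j$.
\item An equivariant functor $F:\sC\to\sD$ that is left $t$-exact on each $\sC^{K_{x,r},\xi_j}$ is left $t$-exact on $\sC^{K_{x,r+}}$.
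\end{enumerate}
\end{lem}

\begin{proof}
Stratify the orbits by smooth varieties, each closed in an affine open subset of $\fv_{x,r}$. After refining, each stratum has a finite \'etale cover $U$ such that the map $f:U\to\fv_{x,r}$ has the form $u\mapsto g(u)\xi$, with $\xi=\xi_j$ and $g:U\to P_x$. Then $M$ is a finite extension of summands of the objects $f_*f^!M$. Using $g$, we view $f^!$ and $f_*$ as natural functors
\[
\sC^{K_{x,r+}}\xrightarrow{f^!}D(U)\otimes\sC^{K_{x,r},\xi}\xrightarrow{f_*}\sC^{K_{x,r+}}.
\]

Let $e$ be the kernel of $(K_{x,r},\xi)$-averaging. Then $f_*f^!M$ is the value at $\Delta_*\omega_U$ of the functor
\begin{equation}\label{eq:conj}
D(U)\otimes D(U)\to\sC,\qquad \sF\boxtimes\sF'\mapsto g_*\sF\star e\star(g^{-1})_*\sF'\star M .
\end{equation}
As $U$ is smooth and affine, $\Delta_*\omega_U$ lies in the thick subcategory spanned by $D_U\boxtimes D_U$. This proves (1).

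For (2), the functor $\on{id}_{D(U)}\otimes F$ is left $t$-exact, so it suffices to show that $f^!$ and $f_*$ are. Put $H=P_x/K_{x,r+}$ and $A=K_{x,r}/K_{x,r+}$, and consider first the $H$-category $D(H)$. Up to an automorphism and an exponential twist, Fourier transform along $A$ identifies $f^!$ and $f_*$ with pullback and pushforward along
\[
U\times A\backslash H\to\fv_{x,r}\times A\backslash H .
\]
This map is a finite \'etale map followed by a closed embedding and an affine open embedding. So $f_*$ is $t$-exact, and $f^!$ is composed of $t$-exact functors and the right adjoint of a $t$-exact functor. This description survives tensoring with $\sC^{K_{x,r+}}$, and we conclude by (T1).
\end{proof}

\subsection{Main result}

\begin{prop}\label{p:descent}
Let $\sC$ have depth $\leq r_0$.
\begin{enumerate}
\item Let $r_0=0$. A thick subcategory of $\sC^+$ that contains $\sC^{\Io,+}$ and is stable under bounded kernels contains $\sC^{K_n,+}$ for every $n$.
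\item An equivariant functor $F:\sC\to\sD$ is left $t$-exact if it is so on every $\sC^{K_{x,r_0+}}$. For $r_0=0$, it is enough that $F$ be $t$-exact on $\sC^{\Io}$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $M=\on{colim}_n\Av_*^{K_n}M$, it suffices in both parts to treat each $\sC^{K_{x,r+}}$. For bounded $r$ there are finitely many groups $K_{x,r+}$ up to conjugacy. We may therefore induct on the least $s$ such that the group contains some $K_{y,s+}$, and assume $s=r$.

If $r>r_0$, Theorem \ref{t:mp} lets us apply Lemma \ref{l:orbit}, with each $\sC^{K_{x,r},\xi_j}$ contained in some $\sC^{K_{y,r}}$. As $K_{y,r}=K_{y,s+}$ for some $s<r$, this is the inductive step.

It remains to pass from $\Io$ to $K_{x,0+}$. After conjugating, $\Io$ is the preimage of a maximal unipotent subgroup $N_x\subset L_x$.

For (1), the delta sheaf at $1\in L_x$ is a summand of the Springer sheaf. Filter the latter using the Bruhat cells $U$ in the flag variety of $L_x$, which lift to $P_x$. Each graded piece acts on $M$ by the value of \eqref{eq:conj} at $\Delta_*\omega_U$, up to shift, where $e$ is now $\Io$-averaging. We conclude as before.

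For (2), we follow \cite{RY}. Put $\sC'=\sC^{K_{x,0+}}$. By \cite[Lemmas 2.8, 2.10]{RY}, there is an affine localization $\ft^{*,\circ}$ of $\ft^*$, faithfully flat over $\ft^*/W_{L_x}$, and a natural $t$-exact functor between weak invariants
\[
(\sC'^{N_x})^{T,w}\otimes_{\ft^*}\ft^{*,\circ}\to\sC'^{L_x,w}\otimes_{\ft^*/W_{L_x}}\ft^{*,\circ}
\]
with a fully faithful left adjoint. So every coconnective object of the target comes from a coconnective object of the source. As $F$ is $t$-exact on the source, it is left $t$-exact on the target. Finally, weak averaging gives a natural conservative $t$-exact functor from $\sC'$ to the target.
\end{proof}

\section{The tempered quotient}\label{s:temp}

\subsection{The affine Hecke category}
Let $\sH=D(\Fl)^I$, and let $\sH^b\subset\sH$ consist of the objects that are compact in $D(\Fl)$. It contains the Wakimoto sheaves $J_\mu$ for $\mu\in\ld\Lambda$. These are multiplicative in $\mu$, and $J_\mu=j_{\mu,!}$ for antidominant $\mu$. It also contains the central sheaves $Z_V$ for $V\in\on{Rep}(\ld G)$, which act $t$-exactly on $\sH$ \cite{Ga}.

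Let $\St=Y\times_{\ld\fg/\ld G}Y$ be the derived Steinberg stack, with diagonal $\Delta:Y\to\St$.

\begin{thm}[\cite{AB,Be}]\label{t:bez}
There is a monoidal equivalence $\sH^b\simeq\Coh(\St)$, and a compatible equivalence of right modules $\Whit^1(D(\Fl))\simeq\QCoh(Y)$ that sends $\Psi(\delta_1)$ to $\sO_Y$.

The monoidal functor $\Phi:\QCoh(Y)\to\sH$ corresponding to $\Delta_*$ sends $\sO(\mu)$ to $J_\mu$. It sends $V\otimes\sO$ with its tautological endomorphism to $Z_V$ with its logarithm of monodromy, compatibly with tensor products.
\end{thm}

See \cite{CD,Na} for these equivalences at the level of DG categories.

\subsection{}
The category $\sH$ is a quotient of $\on{Ind}(\sH^b)=\mathsf{IndCoh}(\St)$. The kernel acts by zero on $\QCoh(Y)$, so it maps to zero in $\QCoh(\St)$. We obtain a monoidal functor $q:\sH\to\QCoh(\St)$. The inclusion of the ideal of perfect complexes gives it a fully faithful left adjoint, which is a map of bimodules.

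Call a $G(K)$-category $\sC$ \emph{unipotent} if it is generated by $\sC^I$. In that case $\sC=D(\Fl)\otimes_\sH\sC^I$ by Lemma \ref{l:morita}. We define
\[
q:\sC\to\sC^\temp:=D(\Fl)\otimes_\sH\QCoh(\St)\otimes_\sH\sC^I ,
\]
borrowing the terminology of \cite{AG}. This functor has a fully faithful equivariant left adjoint.

We have $\QCoh(\St)=\QCoh(Y)\otimes_{\QCoh(\ld\fg/\ld G)}\QCoh(Y)$ and $\Whit^1(\sC)=\QCoh(Y)\otimes_\sH\sC^I$. Putting $\sW=D(\Fl)\otimes_\sH\QCoh(Y)$, we get a natural equivalence
\begin{equation}\label{eq:temp}
\sC^\temp\simeq\sW\underset{\QCoh(\ld\fg/\ld G)}{\otimes}\Whit^1(\sC).
\end{equation}

\subsection{A boundedness criterion}

\begin{prop}\label{p:bound}
Let $\sC$ be unipotent, and suppose each $Z_V$ acts $t$-exactly on $\sC^I$.
\begin{enumerate}
\item There are a finite set $\Sigma\subset\ld\Lambda$ and an integer $c$ with the following property. If $M\in\sC^I$ and $\Psi(J_\mu\star M)$ lies in degrees $\geq0$ for all $\mu\in\Sigma$, then $H^i(M)=0$ for $i<-c$.
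\item The kernel of $q$ lies in $\bigcap_n\sC^{\leq-n}$. Consequently, $q$ is fully faithful on $\sC^+$ and on $\sC^{I,+}$.
\end{enumerate}
\end{prop}

\begin{proof}
The embedding $\iota:\St\to Y\times_{\mathbb B\ld G}Y$ is the derived zero locus of a section of $\ld\fg\otimes\sO$ on a smooth stack. Hence $\sP=\iota^*\iota_*\Delta_*\sO_Y$ is perfect. Viewed in $\sH$, the fiber of $\sP\to\delta_1$ is an extension of the objects $Z_{\wedge^j\ld\fg^*}[j]$ with $j\geq1$.

By the hypothesis, $H^i(\sP\star\tau^{\leq i}M)\to H^i(M)$ is then surjective. Therefore so is
\[
H^i(\sP\star M)\to H^i(M).
\]

Let $\Xi=\Av_*^I\Psi(\delta_1)$. On $\sH^b$ the functor $\Psi$ is pushforward along a projection $\St\to Y$. By (W1), $\Xi$ is thus a shift of the relative dualizing complex, which is a shifted line bundle. The map $\St\to\mathbb B\ld B\times\mathbb B\ld B$ is affine, so $\sP$ lies in the thick subcategory spanned by finitely many objects $J_\nu\star\Xi\star J_\mu$. Now
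\[
J_\nu\star\Xi\star J_\mu\star M=J_\nu\star\Av_*^I\Psi(J_\mu\star M),
\]
and (1) follows from (T2).

If $M\in\sC^I$ and $qM=0$, then every $\Psi(J_\mu\star M)$ vanishes. By (1), $M$ has no cohomology, so it lies in $\bigcap_n\sC^{\leq-n}$. The kernel of $q$ is generated under colimits by objects $\sF\star M$ with $M$ of this kind and $\sF\in D(\Fl)$ compact. So (2) follows from (T2).
\end{proof}

\section{Kac-Moody modules with ramified central character}\label{s:km}

\subsection{Naive and renormalized categories}\label{ss:km}
Let $n\geq1$. Let $S\subset\Op^{\leq n}$ be a point, or a subscheme defined by fixing finitely many Laurent coefficients of the $v_i$. With the notation of \cite[\S6]{Ra1}, put
\[
\sM_S=\gmod_{\on{ord}_n,naive}\underset{\QCoh(\Op^{\leq n})}{\otimes}\QCoh(S).
\]
It has commuting actions of $G(K)$ and $\QCoh(S)$. The forgetful functor $i_*:\sM_S\to\gmod$ is equivariant, conservative and $t$-exact. The heart of $\sM_S$ consists of the modules on which the center acts through $\sO(S)$.

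The affine Skryabin theorem, in the form \cite[\S8.4]{Ra1}, gives a $t$-exact $\QCoh(S)$-linear equivalence
\begin{equation}\label{eq:skryabin}
\Whit^n(\sM_S)\simeq\QCoh(S).
\end{equation}

For $S=\Op_\lambda$, let $\sM_S^c$ consist of the objects $M$ with $i_*M$ compact, and define $\gmod_\lambda=\on{Ind}(\sM_S^c)$. Objects of $\sM_S^c$ are bounded and are $K_m$-equivariant for large $m$. They are also \emph{almost compact}: $\Hom(M,-)$ commutes with filtered colimits that are uniformly bounded below. The proof in \cite[\S\S6.6, 6.8]{Ra1} applies, since $\Op$ is the product of $S$ with an ind-finite-dimensional affine space.

\subsection{Supports}\label{ss:monomials}
Let $v_{i,e}$ be the central element given by the coefficient of $t^{-e-d_i}$ in $v_i$. It is a sum of monomials of $T$-weight zero and total degree $e$, each with at most $d_i$ factors. Its symbol is the corresponding coefficient of $p_i$. Given $x$, we order the monomials so that factors of larger $x$-degree act first.

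The following calculation is that of \cite{CK,Ya}.

\begin{lem}\label{l:support}
Let $r>0$. Suppose that the opers in $S$ have slope $\leq r$, and that $v_{i,rd_i}$ has constant value $c_i$ on $S$ (with $c_i=0$ if $rd_i\notin\bZ$). Then $\sM_S^{K_{x,r+}}$ is supported on the locus $\{p_i=c_i\text{ for all }i\}$.
\end{lem}

\begin{proof}
If $rd_i\notin\bZ$ then $p_i$ vanishes on $\fv_{x,r}$, so assume $rd_i\in\bZ$. The category $\gmod^{K_{x,r+}}$ is generated under colimits by
\[
Q=\ind_{\on{Lie}K_{x,r+}}(k)=\ind_{\on{Lie}K_{x,r}}\sO(\fv_{x,r}).
\]
A monomial in $v_{i,rd_i}$ kills the generator of $Q$ unless it has $d_i$ factors, all of degree $r$. So $v_{i,rd_i}$ acts on $Q$ through multiplication by $p_i$ on $\sO(\fv_{x,r})$.

Let $M\in\sM_S^{K_{x,r+}}$ be a $*$-extension from the open set $p_i\neq c_i$. Then
\[
\Hom(Q,i_*M)=\Hom\big(Q[(p_i-c_i)^{-1}],i_*M\big).
\]
On the right, $v_{i,rd_i}-c_i$ is invertible on the source and zero on the target. Hence $M=0$.
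\end{proof}

The common zeros of the $p_i$ form the unstable locus. With Theorem \ref{t:mp}, this recovers Yang's theorem that \emph{$\sM_S$ has depth $\leq r_0$ if the opers in $S$ have slope $\leq r_0$}.

\subsection{Verma modules}
In this subsection $\lambda\in\ft^*$ is arbitrary. The module $\bM_\lambda$ is free over $\sO(\Op_\lambda)$, and this algebra is its algebra of endomorphisms \cite[Thm. 9.5.3]{Fr}.

\begin{lem}\label{l:monodromic}
Let $S$ be $\Op_\lambda$ or one of its points. Then $\sM_S^{\Io}$ is generated under colimits by $(I,\nu)$-equivariant objects with $\nu\in W\cdot\lambda$. Every object of its heart is a transfinite extension of such objects of the heart.
\end{lem}

\begin{proof}
For $M\neq0$ in $\sM_S^{\Io}$, the complex of $\on{Sym}(\ft)$-modules $\Hom(\ind_{\on{Lie}\Io}k,i_*M)$ is non-zero. The elements $v_{i,0}$ act on it through the Harish-Chandra homomorphism, so its cohomology is supported on $W\cdot\lambda$. Thus $\Hom(\bM_\nu,i_*M)\neq0$ for some $\nu\in W\cdot\lambda$, and $\Av_*^{I,\nu}M\neq0$. If $M$ lies in the heart, we get in the same way a non-zero map $\bM_\nu\to M$, whose image is $(I,\nu)$-equivariant.
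\end{proof}

In particular, $\sM_S$ is unipotent when $\lambda\in\Lambda$. The next lemma is well known (cf. \cite{FG1,Ra2}).

\begin{lem}\label{l:verma}
\begin{enumerate}
\item Under \eqref{eq:skryabin}, $\Psi(\bM_\lambda)\simeq\sO_{\Op_\lambda}$.
\item Suppose $(\lambda+\rho,\ld\alpha)\notin\bZ_{>0}$ for all $\alpha>0$. Then $j_{\mu,!}\star\bM_\lambda\simeq\bM_\lambda$ for antidominant $\mu$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The Verma module for $\fg$ is free of rank one over $U(\fn^-)$. By the Kostant-Skryabin equivalence, its image under $\Psi$ is $Q\otimes_{Z(\fg)}k$, where $Q=U(\fg)\otimes_{U(\fn^-)}\psi$. Now $\Psi$ commutes with induction from $\fg[[t]]$. The induction of $Q$ corresponds to $\sO_{\Op^{\leq1}}$ by \cite[\S\S4--5]{Ra2}, with $Z(\fg)$ acting through the residue.

(2) Let $s$ be the reflection in a simple affine root with finite part $\beta$. Localization for $SL_2$ gives $j_{s,!}\star\bM_\nu\simeq\bM_{s\cdot\nu}$ whenever $(\nu+\rho,\ld\beta)\notin\bZ_{>0}$. Apply this along a reduced word for $t^\mu$. The positive affine roots made negative by $t^\mu$ have positive finite parts, so the condition holds at each step. Finally, $t^\mu\cdot\lambda=\lambda$ at the critical level.
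\end{proof}

\section{The localization theorem}\label{s:loc}

\subsection{The residue map}
In this section and the next, $\lambda\in\Lambda$ and $\lambda+\rho$ is antidominant. We put $S=\Op_\lambda$ and $\bM=\bM_\lambda$. The residue of Deligne's extension defines a map $u:S\to\ld\fg/\ld G$.

\begin{lem}\label{l:smooth}
The map $u$ has a unique lift $\pi:S\to Y$. It is the composition of a coordinate projection $S\to\mathbb A^m$ and a smooth map $\mathbb A^m\to Y$.
\end{lem}

\begin{proof}
Let $\eta=w_0(\lambda+\rho)$. Let $\ld P$ be the standard parabolic whose Levi is the centralizer of $\eta$, and let $\ld{\mathfrak u}$ be its nilradical. By \cite[\S2.9]{FG1}, $S$ is the scheme of gauge classes of the connections
\[
\partial_t+t^{-1}\Big(\sum_i t^{(\eta,\ld\alpha_i)}\ld f_i+b(t)\Big),\qquad b(t)\in\ld{\mathfrak b}[[t]],\quad b(0)\in\ld{\mathfrak u}.
\]
Their residues define a map $S\to(\mathbb O+\ld{\mathfrak u})/\ld P$, where $\mathbb O$ is the regular nilpotent orbit of the Levi. The target is an open substack of $Y$, so we obtain $\pi$.

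As $Y$ has finite type, $\pi$ factors through some $\mathbb A^m$. As $b(0)\in\ld{\mathfrak u}$ is arbitrary, $\pi$ is submersive at every point. In particular $u$ is generically regular, and the lift is unique there. It is then unique everywhere, because $S$ is integral and $Y\to\ld\fg/\ld G$ is separated.
\end{proof}

\subsection{The Hecke property}

\begin{thm}[Frenkel-Gaitsgory, \cite{FG2}]\label{t:fusion}
For $M\in\sM_S^{I,\heart}$, the object $Z_V\star M$ lies in the heart, and there is a functorial isomorphism $Z_V\star M\simeq u^*(V\otimes\sO)\otimes_{\sO(S)}M$. It is compatible with tensor products and matches monodromy with the residue.
\end{thm}

(See \cite[App. A]{Ra1} for the comparison of their convolution with ours.) It follows that Proposition \ref{p:bound} applies to $\sM_S$, and to $\sM_\chi$ for $\chi\in S$.

\begin{prop}\label{p:eigen}
For vector bundles $\sE$ on $Y$, there are isomorphisms $\Phi(\sE)\star\bM\simeq\pi^*\sE\otimes_{\sO(S)}\bM$, functorial in $\sE$ and compatible with tensor products.
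\end{prop}

\begin{proof}
The bundle $\sE$ is an iterated extension of line bundles $\sO(\mu)$. By Lemma \ref{l:verma}, $\Phi(\sE)\star\bM$ is an iterated extension of copies of $\bM$. So it lies in the heart and is flat over $S$.

Present $\sE$ by sums of bundles $V\otimes\sO(\mu)$. By Theorem \ref{t:fusion} and the equality $\on{End}(\bM)=\sO(S)$, we get $\Phi(\sE)\star\bM\simeq\omega(\sE)\otimes\bM$ for a finitely presented module $\omega(\sE)$. It is flat because $\bM$ is free. Thus $\omega$ is an exact monoidal functor from vector bundles on $Y$ to vector bundles on $S$.

By Theorem \ref{t:fusion}, $\omega$ respects the symmetry on the bundles $V\otimes\sO$. Every $\sE$ is a subquotient bundle of one of these, so $\omega$ is symmetric monoidal. By Tannaka duality, it is pullback along a map $S\to Y$. This map lifts $u$, again by Theorem \ref{t:fusion}, so it equals $\pi$.
\end{proof}

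\subsection{Construction of the functor}
The objects in Proposition \ref{p:eigen} lie in the heart, so no higher coherence data are needed. Also, $\QCoh(Y)$ and $\QCoh(S)$ are the ind-completed derived categories of their exact categories of vector bundles. So $E\mapsto E\otimes\bM$ defines a functor $\QCoh(S)\to\sM_S^I$ that is linear over both. Equivalently, we have an equivariant $\QCoh(S)$-linear functor
\[
\Gamma:\sA:=D(\Fl)\underset{\QCoh(Y)}{\otimes}\QCoh(S)\to\sM_S,\qquad\sF\boxtimes\sO_S\mapsto\sF\star\bM .
\]

As $\pi$ is affine, $\sA$ is compactly generated by the objects $\sF\boxtimes\sO_S$ with $\sF$ compact. Their images lie in $\sM_S^c$ because $\Fl$ is ind-proper \cite[Lemma 7.12.1]{Ra1}. We define $\GH$ as the ind-extension of $\Gamma:\sA^c\to\sM_S^c$.

\begin{thm}\label{t:main}
The functor $\GH:\sA\to\gmod_\lambda$ is an equivalence.
\end{thm}

\subsection{Intermediate results}
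Let $\sG\subset\sM_S^+$ be the smallest thick subcategory that contains $\Gamma(\sA^c)$ and is closed under filtered colimits that are uniformly bounded below.

\begin{lem}\label{l:ff}
The functor $\Gamma$ is fully faithful on $\sA^c$.
\end{lem}

\begin{lem}\label{l:iwahori}
Every object of $\sM_S^{I,\heart}$ lies in $\sG$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{t:main}]
We first check that $\sG$ is stable under a bounded kernel $\sE$. For $\sF\in D(\Fl)$ compact, $\sE\star\sF$ is a bounded complex on a Schubert variety. It is a filtered colimit of coherent complexes on that variety in a fixed range of degrees, and their convolutions with $\bM$ are uniformly bounded below. So $\sE\star\sF\star\bM\in\sG$. By (T2), it follows that $\sE\star\sG\subset\sG$.

By Lemmas \ref{l:iwahori} and \ref{l:monodromic}, $\sG$ contains $\sM_S^{\Io,\heart}$, and hence $\sM_S^{\Io,+}$. As $\sM_S$ has depth $0$, Proposition \ref{p:descent} gives $\sM_S^c\subset\sG$.

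By almost compactness, the restricted Yoneda functor $\sM_S^+\to\on{Ind}(\sM_S^c)$ commutes with the colimits used to define $\sG$. By Lemma \ref{l:ff}, $\GH$ is fully faithful, so its essential image is closed under colimits. That image therefore contains the image of $\sG$, and in particular all of $\sM_S^c$.
\end{proof}

\section{Equivariant categories}\label{s:equiv}

\subsection{Whittaker equivariance}
By Theorem \ref{t:bez}, $\Whit^1(\sA)=\QCoh(S)$. On it, $\Gamma$ is the functor $E\mapsto E\otimes\Psi(\bM)$. By Lemma \ref{l:verma}, this is an equivalence onto $\Whit^1(\sM_S)$. So \eqref{eq:temp} shows that $\Gamma$ induces equivalences
\begin{equation}\label{eq:temp-equiv}
\sM_S^\temp\simeq\sA^\temp\simeq\sW\underset{\QCoh(\ld\fg/\ld G)}{\otimes}\QCoh(S).
\end{equation}

\begin{proof}[Proof of Lemma \ref{l:ff}]
The functor $q$ is fully faithful on $\sM_S^+$. By \eqref{eq:temp-equiv}, it suffices to show that $q$ is fully faithful on $\sA^c$. For compact $\sF$ and $\sF'$ we have
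\[
\Hom_\sA(\sF\boxtimes\sO_S,\sF'\boxtimes\sO_S)=\Hom_{D(\Fl)}\big(\sF,\sF'\star\Phi(\pi_*\sO_S)\big),
\]
and the same formula holds in the tempered quotients.

The functor $\Phi$ sends vector bundles to the heart, and coherent sheaves on $Y$ have locally free resolutions of length at most $\dim\ld\fn$. So $\Phi(\pi_*\sO_S)$ is bounded below, and so is its convolution with $\sF'$. Now apply Proposition \ref{p:bound} to $D(\Fl)$.
\end{proof}

\subsection{Iwahori equivariance}
Let $X=\St\times_YS$, with projection $\varpi:X\to S$. By \eqref{eq:temp-equiv}, we have $(\sM_S^\temp)^I\simeq\QCoh(X)$. Under this equivalence, $q(h\star\bM)$ is the pullback of $h\in\Coh(\St)$, and
\begin{equation}\label{eq:coeff}
\Psi(J_\mu\star M)=\varpi_*\big(qM\otimes\sO(\mu)\big).
\end{equation}

\begin{proof}[Proof of Lemma \ref{l:iwahori}]
\emph{Step 1.} We compare the two $t$-structures. The scheme $X$ is closed in a flag bundle over $S$. A very ample $\sO(\mu)$ embeds it in a projective bundle. Beilinson's resolution of the diagonal builds the pushforward of $qM$ to that bundle from finitely many of the objects \eqref{eq:coeff}. By (T2) and (W1), there is thus a $c$ with
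\[
q(\sM_S^{I,\geq0})\subset\QCoh(X)^{\geq-c}.
\]
Conversely, by \eqref{eq:coeff} and Proposition \ref{p:bound}, there is a $c'$ such that every $M\in\sM_S^{I,+}$ with $qM\in\QCoh(X)^{\geq-c}$ lies in degrees $\geq-c'$.

\emph{Step 2.} By Lemma \ref{l:smooth}, $X$ is the limit of the finite type derived schemes $X_m=\St\times_Y\mathbb A^m$ along flat maps. Call an object of $\QCoh(X)$ \emph{coherent} if it is pulled back from some $\Coh(X_m)$.

Each map $X_m\to\St$ is smooth and affine, so the pullbacks from $\Coh(\St)$ span $\Coh(X_m)$ as a thick subcategory. Let $\sT\subset\sM_S^{I,+}$ be the thick subcategory spanned by $\sH^b\star\bM$. As $q$ is fully faithful on $\sT$, every coherent object lies in $q(\sT)$.

\emph{Step 3.} Let $M\in\sM_S^{I,\heart}$. Write $qM$ as a filtered colimit of perfect complexes and apply $\tau^{\geq-c}$. This expresses $qM$ as a filtered colimit of coherent objects in degrees $\geq-c$.

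By Step 2, the diagram lifts to a diagram $(M_a)$ in $\sT$. By Step 1, each $M_a$ lies in degrees $\geq-c'$. So $\on{colim}M_a$ is bounded below and lies in $\sG$. It has the same image under $q$ as $M$, so it is isomorphic to $M$.
\end{proof}

\section{Exactness}\label{s:exact}

\subsection{}
We now prove Theorem \ref{t:indep} (1). Let $\chi$ be a unipotent oper. Restricting \eqref{eq:temp-equiv} to $\chi$ gives
\[
\sM_\chi^\temp\simeq\sW\underset{\QCoh(\ld\fg/\ld G)}{\otimes}\Vect ,
\]
where the action on $\Vect$ is through the point $u(\chi)$. This point depends only on the local system.

We have $\sM_\chi^\temp=\overline{\sM}_\chi$. Indeed, $\ker q$ is concentrated in degree $-\infty$ by Proposition \ref{p:bound}. Conversely, a $G(K)$-stable subcategory concentrated in degree $-\infty$ meets $\Whit^1(\sM_\chi)=\Vect$ in zero. By \eqref{eq:coeff}, $q$ kills its $I$-invariants, and so kills the subcategory itself.

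We thus obtain an equivariant equivalence $\Theta:\overline{\sM}_{\chi_1}\to\overline{\sM}_{\chi_2}$ that is the identity on $\Whit^1=\Vect$. It remains to show that $\Theta$ is $t$-exact.

\subsection{}
The Iwahori-Whittaker perverse sheaves on $\Fl$ form a highest weight category \cite{AB}. Its standard and costandard objects are $\Psi(j_{w,!})$ and $\Psi(j_{w,*})$, for $w$ minimal in $Ww$. Let $T_w$ be the tilting objects. By (T3) and (W1), the natural functors
\[
T_w\star-:\overline{\sM}_\chi^{\,I}\to\Whit^1(\overline{\sM}_\chi)=\Vect
\]
are $t$-exact. They are jointly conservative by \eqref{eq:coeff}, since each $\Psi(J_\mu)$ is a finite complex of tilting objects. So they determine the $t$-structure, and $\Theta$ is $t$-exact on $I$-invariants.

By Lemma \ref{l:monodromic}, $\Theta$ and $\Theta^{-1}$ preserve the hearts of the $\Io$-invariants. Hence both are left $t$-exact there, and so both are $t$-exact there. By Proposition \ref{p:descent}, both are left $t$-exact on the whole category. This completes the proof.

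\section{Generic irregular opers}\label{s:wild}

\subsection{Statement}
Fix an integer $r\geq1$ and a regular $\xi\in\ft^*$. Put $n=r+1$ and $\Omega=G\xi\subset\fv_{0,r}$. Let $S\subset\Op^{\leq n}$ be the affine space of opers whose leading term is the image of $\xi$. We view $\xi$ as a character of $T_r=T(O)\cap K_r$.

The hyperplanes $\alpha(y)+j=r/2$ divide $\ld\Lambda\otimes\mathbb R$ into chambers. For $y$ in a chamber, let $H_y$ be generated by $T_r$ and the root subgroups of $y$-degree $>r/2$. It is abelian modulo $K_{y,r+}$, so $\xi$ extends to a character of $H_y$ that is trivial on root subgroups.

Fix a small generic dominant $y_0$, and put $H=H_{y_0}$ and $\widetilde H=T(O)H$. A character $\theta$ of $\ft[[t]]$ extending $\xi$ defines a character sheaf on $\widetilde H$, which depends only on $\theta$ modulo $\Lambda$. Let $\sA_\theta$ be the category of twisted $D$-modules on $G(K)/\widetilde H$ that corepresents $\sC\mapsto\sC^{\widetilde H,\theta}$. Below we construct an action of $\ld\Lambda$ on it.

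\begin{thm}\label{t:wild}
For each $\chi\in S(k)$ there is a character $\theta=\theta(\chi)$ and an equivariant equivalence from the coinvariants
\[
(\sA_\theta)_{\ld\Lambda}\simeq\sM_\chi .
\]
Modulo $\Lambda$, the character $\theta(\chi)$ depends only on the local system of $\chi$.
\end{thm}

\subsection{Comparison with the Whittaker model}
We claim that there is a natural equivalence, $t$-exact up to shift,
\begin{equation}\label{eq:H-whit}
\sC^{H,\xi}\simeq\Whit^n(\sC[\Omega]).
\end{equation}

For $1\leq a\leq r$, let $H^a=N(t^aO)\,T_r\,N^-(t^{n-a}O)$, so that $H=H^{\lceil r/2\rceil}$. These groups contain $K_r$ and carry the characters $\xi$ and $\xi'=\xi+\psi$. For either character, the commutator pairing of $\fn t^a$ with $\fn^-t^{r-a}$ is triangular, with diagonal entries $\xi(\ld\alpha)\neq0$. So root exchange (\S\ref{ss:exchange}) applies to $H^a$ and $H^{a+1}$. Also, $(H^1,\xi)$ and $(H^1,\xi')$ are conjugate under $N$. Thus
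\[
\sC^{H,\xi}\simeq\sC^{H^1,\xi}\simeq\sC^{H^1,\xi'}\simeq\sC^{H^r,\xi'}.
\]

The $(N^-(tO),\psi)$-invariants of $\sC[\Omega]$ are supported on the points of $\Omega$ that restrict to $\psi$ on $\fn^-$. By Kostant's theorem, these form a free $N^-$-orbit, which contains $\xi'$. So taking further $N^-$-invariants is the same as taking the fiber at $\xi'$, which is $\sC^{H^r,\xi'}$. This last equivalence is $t$-exact up to shift, because the functor $f_*$ in the proof of Lemma \ref{l:orbit} is $t$-exact. This proves \eqref{eq:H-whit}.

By Lemma \ref{l:support}, $\sM_S^{K_n}=\sM_S[\Omega]$. So \eqref{eq:skryabin} gives $\sM_S^{H,\xi}\simeq\QCoh(S)$ and $\sM_\chi^{H,\xi}\simeq\Vect$. Let $\bL$ be the simple object in the heart of the latter.

\subsection{The lattice action}
Let $A_{y,y'}:\sC^{H_y,\xi}\to\sC^{H_{y'},\xi}$ be $*$-averaging, shifted by the number of walls between $y$ and $y'$. It commutes with $T(O)$. For adjacent chambers it is a root exchange, so it is a $t$-exact equivalence with inverse $A_{y',y}$.

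If no wall separates $y'$ from both $y$ and $y''$, then $H_{y'}=(H_{y'}\cap H_{y''})(H_{y'}\cap H_y)$. Hence
\[
A_{y',y''}A_{y,y'}\simeq A_{y,y''}.
\]
Crossing one wall at a time, we deduce that this relation always holds, and that every $A_{y,y'}$ is a $t$-exact equivalence.

Since $t^\mu H_yt^{-\mu}=H_{y-\mu}$, we get natural $t$-exact autoequivalences $\tau_\mu=A_{y_0-\mu,y_0}\circ t^\mu$ of the $T(O)$-category $\sC^{H,\xi}$, with $\tau_\mu\tau_\nu\simeq\tau_{\mu+\nu}$. Their natural automorphisms are scalars. So they form a $2$-group, an extension of $\ld\Lambda$ by $\mathbb Bk^\times$.

This $2$-group acts on $\sM_S^{H,\xi}\simeq\QCoh(S)$ by tensoring with line bundles. As $S$ is an affine space, its Picard groupoid is $\mathbb Bk^\times$. The action therefore splits the extension. We obtain a natural action of $\ld\Lambda$ on $\sC^{H,\xi}$ that commutes with $T(O)$ and is trivial on $\sM_\chi^{H,\xi}$ for every $\chi\in S$. By the Yoneda lemma, $\ld\Lambda$ also acts on $\sA_\theta$.

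\begin{lem}\label{l:mackey}
Let $\delta\in\sA_\theta$ be the delta sheaf at the base point. Then $\sA_\theta^{H,\xi}=\bigoplus_{\mu\in\ld\Lambda}\Vect\cdot\tau_\mu\delta$.
\end{lem}

\begin{proof}
Let $\fh=\on{Lie}H$, and let $E\subset\fg^*((t))dt$ be the set of functionals that restrict to $\xi$ on $\fh$. Suppose that the orbit of a field-valued point $g$ supports an equivariant object. Then $\xi$ and $g\xi$ agree on $\fh\cap g\fh$, so $E$ meets $gE$.

An element of $E$ is $\xi t^{-n}dt$ plus terms of higher degree, and its root components have $y_0$-degree $>-r/2$. As $\xi$ is regular, a root component of degree $e$ can be removed, up to higher terms, by a root element of degree $e+r>r/2$. So every element of $E$ is $H$-conjugate to an element of $\ft^*((t))dt$ with leading term $\xi t^{-n}dt$. Two such elements can be conjugate only by $T(K)$. Therefore $g\in Ht^\mu\widetilde H$ for some $\mu$.

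The object $\tau_\mu\delta$ is the $*$-extension of the simple equivariant object on this orbit. So these objects generate under colimits. Finally, $\Hom(\tau_\mu\delta,\tau_\nu\delta)=\Hom(\delta,\tau_{\nu-\mu}\delta)$ is $k$ if $\mu=\nu$ and zero otherwise.
\end{proof}

\subsection{The character $\theta$}
The vectors of $\bL$ on which $\fh$ acts by $\xi$ form a non-zero $\ft[[t]]$-module. Let $h_j$ be the $\ft^*$-valued operator by which $\ft t^j$ acts on it. Put $h(t)=\sum_{j=0}^rh_jt^{-j-1}$, so that $h_r=\xi$.

Consider a monomial in $v_{i,e}$ with $e\geq(d_i-1)r$, ordered by $y_0$-degree as in \S\ref{ss:monomials}, that does not kill this module. All its factors have degree at most $r$, and hence at least $0$. Its root factors have degree $<r/2$, so there is at most one of them. By $T$-invariance there is none. If it has fewer than $d_i$ factors, then $e=(d_i-1)r$ and all the factors have degree $r$. Therefore
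\[
v_i(t)\equiv p_i(h(t))+a_i\,t^{-(d_i-1)n-1}\pmod{t^{-(d_i-1)n}O},
\]
with constants $a_i$ that depend only on $\xi$.

Let $h^\chi\in\ft^*((t))$ be the solution of $p_i(h^\chi)=v_i$ with leading term $\xi t^{-n}$. The differentials of the $p_i$ at $\xi$ are independent. So the congruence determines $h_{r-1},\dots,h_0$ successively as scalars: $h(t)$ is the polar part of $h^\chi+\nu/t$, where $\nu$ depends only on $\xi$. We let $\theta(\chi)$ be the resulting character of $\ft[[t]]$. Each non-zero vector as above generates $\bL$, so $\bL$ is $(\widetilde H,\theta)$-equivariant.

On the other hand, gauge transform $\chi$ by the appropriate power of $t^{\rho}$, so that it has a pole of order $n$, and diagonalize it. This gives a $\ld T$-connection whose polar part is, up to sign, that of $h^\chi+\nu'/t$. Here $\nu'$ again depends only on $\xi$. Two such connections define isomorphic $\ld G$-local systems exactly when their polar parts differ by an element of $\Lambda/t$ \cite{BV}. This proves the last assertion of Theorem \ref{t:wild}.

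\subsection{Proof of Theorem \ref{t:wild} and Theorem \ref{t:indep} (2)}
For any $x$, the space $\fv_{x,r}$ is the dual of $\on{Lie}L_x$. By Lemma \ref{l:support}, $\sM_\chi^{K_{x,r+}}$ is supported on the orbits of the points $w\xi$, $w\in W$. For $x'$ close to $x$ we have
\begin{equation}\label{eq:nearby}
\sM_\chi^{K_{x,r},w\xi}\subset\sM_\chi^{K_{x',r+}}\subset\sM_\chi^{K_{x,r+}}.
\end{equation}
By Lemma \ref{l:orbit} (1), the subcategory generated by $\sM_\chi^{K_{x,r+}}$ is locally constant in $x$, hence constant. As $\sM_\chi$ has depth $\leq r$, it is generated by $\sM_\chi^{K_n}=\sM_\chi[\Omega]$.

The forgetful functor $\sM_\chi^{\widetilde H,\theta}\to\sM_\chi^{H,\xi}$ is fully faithful on hearts. So $\bL$ is a $\ld\Lambda$-equivariant object of the source, and it defines a functor $(\sA_\theta)_{\ld\Lambda}\to\sM_\chi$. By Lemma \ref{l:mackey}, this is an equivalence on $(H,\xi)$-invariants. By \eqref{eq:H-whit} and (W2), it is an equivalence after applying $[\Omega]$. Its source is generated by $\delta$, which is supported at $\xi\in\Omega$. So Lemma \ref{l:morita} proves Theorem \ref{t:wild}.

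For $\chi_1,\chi_2$ with isomorphic local systems, we obtain an equivariant equivalence $\Theta:\sM_{\chi_1}\to\sM_{\chi_2}$. Shift it so that it is $t$-exact on $\Whit^n=\Vect$. By (W2), it is $t$-exact on $K_n$-invariants. By \eqref{eq:nearby} and Lemma \ref{l:orbit} (2), left $t$-exactness on $K_{x,r+}$-invariants is a locally constant condition on $x$, so it holds for all $x$. Proposition \ref{p:descent} now shows that $\Theta$ is left $t$-exact. The same applies to $\Theta^{-1}$, which completes the proof.

\section{The case of $SL_2$}\label{s:sl2}

\subsection{}
Let $G=SL_2$, so that an oper is an operator $\partial_t^2-v(t)$. Every non-zero leading term is regular semisimple. Two cases of Theorem \ref{t:indep} therefore remain: slope $0$ with non-integral residue, and slope in $\frac12+\bZ$.

\subsection{Non-integral residue}
Let $\chi\in\Op_\lambda$ with $\lambda\notin\Lambda=\bZ$. Its local system determines $\pm\lambda$ modulo $\bZ$. As $\Op_\lambda=\Op_{-2-\lambda}$, we may assume that the weights attached to $\chi_1$ and $\chi_2$ differ by an integer.

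Let $D_\lambda(\Fl)$ be the category that corepresents $(I,\lambda)$-invariants. Let $\sA$ be its coinvariants for the action of $\bZ$ generated by right convolution with the invertible object $j_{-\ld\alpha,!}$. It depends only on $\lambda$ modulo $\bZ$. By Lemma \ref{l:verma} (2), the fiber of $\bM_\lambda$ at $\chi$ defines an equivariant functor $F:\sA\to\sM_\chi$.

Since $\lambda$ is not integral, $j_{w,!}=j_{w,*}$ for all $w$. So the standard and costandard objects of $\Whit^1(D_\lambda(\Fl))$ coincide, and this category is $\bigoplus_{\mu\in\ld\Lambda}\Vect\cdot\Psi(j_{\mu,!})$. Hence $\Whit^1(\sA)=\Vect$. By Lemma \ref{l:verma} (1), $F$ is an equivalence on $\Whit^1$.

We claim that $\Psi$ is conservative on $\sC^{\Io}$, for $\sC=\sA$ and for $\sC=\sM_\chi$. In both cases, $\sC^{\Io}$ is generated under colimits by $(I,\nu)$-equivariant objects $M$ with $\nu\notin\bZ$ (use Schubert cells and Lemma \ref{l:monodromic}, respectively). For such an $M$ we have $\Av_*^{\Io}\Psi(M)=\Xi_\nu\star M$, where $\Xi_\nu=\Av_*^{N}\Psi(\delta_1)$ lies in the semisimple category $D_\nu(\mathbb P^1)^N$.

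By (W1), $\Hom(\delta_1,\Xi_\nu)\neq0$, so a shift of $\delta_1$ is a summand of $\Xi_\nu$. Thus $M$ is a summand of an object in the image of the left adjoint of $\Psi$. This proves the claim.

It follows that $\Psi$ is monadic for both categories, so $F$ is an equivalence on $\Io$-invariants. By Lemma \ref{l:morita}, $F$ is an equivalence. The resulting equivalence $\sM_{\chi_1}\simeq\sM_{\chi_2}$ is $t$-exact on $\Io$-invariants, because $\Psi$ is $t$-exact and conservative. Proposition \ref{p:descent}, applied to it and to its inverse, shows that it is $t$-exact.

\subsection{Half-integral slope}
Let $v=ct^{-2m-1}+\cdots$ with $m\geq1$ and $c\neq0$, so that $r=m-\frac12$. Let $x$ be the barycenter of the fundamental alcove. Then $P_x=I$ and
\[
K_{x,r+}=N(t^mO)\,T_m\,N^-(t^{m+1}O)\supset K_{m+1}.
\]
The space $\fv_{x,r}$ is a plane with coordinates $a=et^{m-1}$ and $b=ft^m$. By Lemma \ref{l:support}, $\sM_\chi^{K_{x,r+}}=\sM_\chi[\Omega]$ for $\Omega=\{ab=c\}$.

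For $y$ in the closed alcove, $K_{y,r+}$ contains $K_{x,r+}$. Since $\sM_\chi$ has depth $\leq r$, it is generated by $\sM_\chi[\Omega]$. For the same reason, Proposition \ref{p:descent} lets us test left $t$-exactness on $\sM_\chi[\Omega]$.

\begin{lem}
The functor $D(G(K))\otimes_{D(I)}\sM_\chi[\Omega]\to\sM_\chi$ is an equivalence.
\end{lem}

\begin{proof}
By Lemma \ref{l:morita}, it suffices to check this after applying $[\Omega]$. Filter the source by the Bruhat cells $IwI$. If $w\neq1$ then $wx\neq x$, so one of $a,b$ has $wx$-degree $>r$. Its root subgroup lies in $wK_{x,r+}w^{-1}$, and the corresponding line in $K_{x,r}/K_{x,r+}$ is normalized by $I$. So $D(K_{x,r+}\backslash IwI/K_{x,r+})$ is supported on a coordinate axis, which misses $\Omega$. Only the cell $w=1$ contributes, and it gives $\sM_\chi[\Omega]$.
\end{proof}

It remains to find a $t$-exact equivalence $\sM_{\chi_1}[\Omega]\simeq\sM_{\chi_2}[\Omega]$ of $I/K_{x,r+}$-categories.

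Write $\chi_1=\partial_t^2-v$ and $\chi_2=\partial_t^2-\tilde v$. Their irregular types agree, so $\sqrt{\tilde v}\equiv\pm\sqrt v$ modulo $t^{-1/2}O$. Hence $\tilde v-v\in t^{-m-1}O$. For $j\geq m$, the coordinate change $t\mapsto t+st^{j+1}$ alters $v$ by
\[
sc\,(2j+1-2m)\,t^{j-2m-1}+\text{higher terms},
\]
and $2j+1-2m\neq0$. By successive approximation, $\chi_2$ is obtained from $\chi_1$ by an automorphism $\gamma$ of the disc with $\gamma(t)\equiv t$ modulo $t^{m+1}$.

The Feigin-Frenkel isomorphism is independent of the coordinate. So $\gamma$ induces a $t$-exact equivalence $\sM_{\chi_1}\simeq\sM_{\chi_2}$ that is equivariant along the automorphism $\gamma$ of $G(K)$. But $\gamma$ acts trivially on $G(O)/K_{m+1}$, and hence on $I/K_{x,r+}$. Passing to $K_{x,r+}$-invariants gives the equivalence we need. This completes the proof of Theorem \ref{t:indep}.

\begin{thebibliography}{BBM}
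\bibitem[AB]{AB} S. Arkhipov, R. Bezrukavnikov, \emph{Perverse sheaves on affine flags and Langlands dual group}, Israel J. Math. 170 (2009).
\bibitem[AG]{AG} D. Arinkin, D. Gaitsgory, \emph{Singular support of coherent sheaves and the geometric Langlands conjecture}, Selecta Math. 21 (2015).
\bibitem[BBM]{BBM} R. Bezrukavnikov, A. Braverman, I. Mirkovi\'c, \emph{Some results about geometric Whittaker model}, Adv. Math. 186 (2004).
\bibitem[Be]{Be} R. Bezrukavnikov, \emph{On two geometric realizations of an affine Hecke algebra}, Publ. Math. IH\'ES 123 (2016).
\bibitem[BGO]{BGO} D. Ben-Zvi, S. Gunningham, H. Orem, \emph{Highest weights for categorical representations}, IMRN (2020).
\bibitem[BV]{BV} D. Babbitt, V. Varadarajan, \emph{Formal reduction theory of meromorphic differential equations: a group theoretic view}, Pacific J. Math. 109 (1983).
\bibitem[CD]{CD} H. Chen, G. Dhillon, \emph{A Langlands dual realization of coherent sheaves on the nilpotent cone}, arXiv:2310.10539.
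\bibitem[CK]{CK} T.-H. Chen, M. Kamgarpour, \emph{Preservation of depth in local geometric Langlands correspondence}, arXiv:1404.0598.
\bibitem[FG1]{FG1} E. Frenkel, D. Gaitsgory, \emph{Local geometric Langlands correspondence and affine Kac-Moody algebras}, arXiv:math/0508382.
\bibitem[FG2]{FG2} E. Frenkel, D. Gaitsgory, \emph{Fusion and convolution: applications to affine Kac-Moody algebras at the critical level}, arXiv:math/0511284.
\bibitem[FG3]{FG3} E. Frenkel, D. Gaitsgory, \emph{$D$-modules on the affine flag variety and representations of affine Kac-Moody algebras}, Represent. Theory 13 (2009).
\bibitem[Fr]{Fr} E. Frenkel, \emph{Langlands correspondence for loop groups}, Cambridge Univ. Press, 2007.
\bibitem[Ga]{Ga} D. Gaitsgory, \emph{Construction of central elements in the affine Hecke algebra via nearby cycles}, Invent. Math. 144 (2001).
\bibitem[Ho]{Ho} R. Howe, \emph{Tamely ramified supercuspidal representations of $GL_n$}, Pacific J. Math. 73 (1977).
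\bibitem[Ka]{Ka} D. Kazhdan, \emph{Representations of groups over close local fields}, J. Analyse Math. 47 (1986).
\bibitem[KS]{KS} M. Kamgarpour, T. Schedler, \emph{Geometrization of principal series representations of reductive groups}, Ann. Inst. Fourier 65 (2015).
\bibitem[Na]{Na} T. Nam, \emph{Iwahori Fundamental Local Equivalence}, arXiv:2608.04207.
\bibitem[Ra1]{Ra1} S. Raskin, \emph{Affine Beilinson-Bernstein localization at the critical level for $GL_2$}, arXiv:2002.01394.
\bibitem[Ra2]{Ra2} S. Raskin, \emph{$\mathcal W$-algebras and Whittaker categories}, Selecta Math. 27 (2021).
\bibitem[Ra3]{Ra3} S. Raskin, \emph{Homological methods in semi-infinite contexts}, arXiv:2002.01395.
\bibitem[RY]{RY} S. Raskin, D. Yang, \emph{Affine Beilinson-Bernstein localization at the critical level}, Ann. of Math. 200 (2024), 487--527. Numbering follows arXiv:2203.13885.
\bibitem[Ya]{Ya} D. Yang, \emph{Categorical Moy-Prasad theory}, arXiv:2104.12917.
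\bibitem[Yi]{Yi} L. Yi, \emph{An explicit local geometric Langlands for supercuspidal representations: the toral case}, arXiv:2506.13179.
\bibitem[Yu]{Yu} J.-K. Yu, \emph{Construction of tame supercuspidal representations}, J. Amer. Math. Soc. 14 (2001).
\end{thebibliography}

\end{document}
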